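\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\cP{{\mathcal P}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cX{{\mathcal X}}
\def\cV{{\mathcal V}}
\def\cB{{\mathcal B}}
\def\mm{{\mathsf m}}
\def\pp{{\mathsf p}}
\def\vs{\varsigma}
\def\xibar{\overline{\xi}}
\def\US{{\mathrm S^{d-1}}}
\def\Prob{\operatorname{\mathbf P}}
\def\Exp{\operatorname{\mathbf E}}
\def\Var{\operatorname{\mathbf{Var}}}
\def\SO{\operatorname{SO}}
\def\vol{\operatorname{vol}}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}
\def\toprob{\overset{\mathbf P}{\longrightarrow}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}

\title[Diffusion and superdiffusion in the Lorentz gas]{Diffusion and superdiffusion in the low-density Lorentz gas}
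\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a test particle in the Lorentz gas converges to Brownian motion, in the limit of low scatterer density followed by the limit of large times $t$, for every scatterer configuration that is admissible in the sense of Marklof and Str\"ombergsson and in every dimension $d\geq2$. The normalization is $\sqrt t$ if the free path length between collisions has finite variance. Otherwise it is given explicitly in terms of the free path distribution, and its order never exceeds $\sqrt{t\log t}$. We also find the asymptotics of the mean-square displacement. For finite unions of lattices, the results confirm a conjecture of Palmer and Str\"ombergsson.
\end{abstract}

\maketitle

\section{Introduction}

In the Lorentz gas, a point particle travels through a fixed array of spherical scatterers, and a basic question is whether its path looks like Brownian motion on large scales. For planar periodic arrays the central limit theorem is due to Bunimovich and Sinai \cite{BS} when the horizon is finite. When the horizon is infinite it holds with normalization $\sqrt{t\log t}$, as shown by Sz\'asz and Varj\'u \cite{SV} and by Chernov and Dolgopyat \cite{CD}. More configurations become accessible in the low-density (Boltzmann-Grad) limit, where the dynamics converges to a random flight process. For Poisson scatterers this process is governed by the linear Boltzmann equation \cite{Gal,Spo,BBS} and is diffusive. For a lattice it was constructed by Marklof and Str\"ombergsson \cite{MS11}, and Marklof and T\'oth \cite{MT} proved that it satisfies an invariance principle with normalization $\sqrt{t\log t}$. Both cases have since been refined; see \cite{LT,BBT} for joint limits and \cite{Li} for rates of convergence.

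Marklof and Str\"ombergsson \cite{MS} later established the Boltzmann-Grad limit for a large class of deterministic point sets, which they call admissible. The class contains typical realizations of the Poisson process, periodic sets and a broad family of quasicrystals. Palmer and Str\"ombergsson \cite{PS} showed that it also contains all finite unions of translated lattices. It is pointed out in \cite[\S1.2]{MS} that a diffusive or superdiffusive limit should emerge at large times, but that this is understood only for Poisson and lattice configurations. For unions of lattices, convergence to Brownian motion is conjectured in \cite[\S1.3]{PS}.

The present paper solves the long-time problem for all admissible sets. We add no hypothesis to those of \cite{MS}. In particular, we assume nothing about the tail of the free path length or the mixing of the limit process.

We fix an admissible set $\cP\subset\RR^d$, $d\geq2$; the definition is recalled in Section \ref{sec:conf}. After a dilation we may suppose that $\cP$ has density one. Put a hard ball of radius $r^d$ at each point of $r^{d-1}\cP$. In these units the mean free path length tends, as $r\to0$, to $\xibar=1/v_{d-1}$, where $v_{d-1}$ is the volume of the open unit ball $\cB\subset\RR^{d-1}$. Let $x_t$ be the position at time $t$ of a particle that has unit speed and is reflected specularly. Its initial position and velocity $(x_0,v_0)$ are distributed according to an absolutely continuous probability measure $\Lambda$ on $\RR^d\times\US$. A particle that starts inside a scatterer stays at rest. By \cite{MS} the limit
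\begin{equation}
F(s):=\lim_{r\to0}\Prob(\text{no collision occurs during }[0,s])
\end{equation}
exists and does not depend on $\Lambda$. Our first result bounds it uniformly in $\cP$.

\begin{thm}\label{thm:tail}
For every admissible $\cP$ of density one and all $s\geq0$,
\begin{equation}\label{eq:tail}
F(s)\leq \frac{\xibar}{\xibar+s}.
\end{equation}
\end{thm}

The long-time behaviour is determined by the function
\begin{equation}
\ell(x):=\int_0^xF(s)\,ds .
\end{equation}
The quantity $2\xibar\,\ell(\infty)$ is the second moment of the free path length between consecutive collisions. Let $W$ be standard Brownian motion in $\RR^d$, and let $\Rightarrow$ denote weak convergence of random curves in $C([0,1],\RR^d)$ with the uniform topology. The next theorem is our main result.

\begin{thm}\label{thm:main}
Let $\cP$ be admissible of density one, and let $\Lambda$ be absolutely continuous. The following hold in the iterated limit $r\to0$, then $T\to\infty$.

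(i) If $\ell(\infty)<\infty$, there is a constant $\sigma>0$, independent of $\Lambda$, such that
\begin{equation}\label{eq:main1}
\bigg(\frac{x_{tT}-x_0}{\sigma\sqrt T}\bigg)_{t\in[0,1]}\Rightarrow W .
\end{equation}
Moreover $\sigma^2\geq\xibar/(12d)$.

(ii) If $\ell(\infty)=\infty$, then
\begin{equation}\label{eq:main2}
\Bigg(\frac{x_{tT}-x_0}{\sqrt{\frac2d\,T\,\ell(\sqrt T)}}\Bigg)_{t\in[0,1]}\Rightarrow W .
\end{equation}
\end{thm}

By \eqref{eq:tail} we have $\frac2dT\ell(\sqrt T)\leq(\xibar/d+o(1))\,T\log T$. Hence no admissible configuration is subdiffusive, none leads to a non-Gaussian stable limit, and none spreads at a higher order than a lattice. For a lattice, $F(s)\sim d\,\Sigma_d^2/s$ with the constant $\Sigma_d$ of \cite{MT}, and \eqref{eq:main2} reduces to the invariance principle proved there.

Weak convergence does not determine second moments, so these need a separate argument.

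\begin{thm}\label{thm:msd}
Under the hypotheses of Theorem \ref{thm:main}, as $t\to\infty$,
\begin{equation}\label{eq:msd}
\lim_{r\to0}\Exp\|x_t-x_0\|^2\sim
\begin{cases}
d\,\sigma^2\,t&\text{if }\ell(\infty)<\infty,\\
2\,t\,\ell(t)&\text{if }\ell(\infty)=\infty .
\end{cases}
\end{equation}
\end{thm}

If $F(s)\sim c/s$ with $c>0$, then \eqref{eq:msd} is twice the value suggested by \eqref{eq:main2}. This doubling is familiar from other superdiffusive billiards \cite{Det,BCD}.

A \emph{grid} is a translate of a lattice of full rank. Two grids $\mathcal L,\mathcal L'$ are \emph{commensurable} if $\mathcal L\cap(\delta\mathcal L'+x)$ is a grid for some $\delta>0$ and $x\in\RR^d$. The main theorem of \cite{PS} says that every finite union of grids is admissible. If the grids fall into $N$ commensurability classes, then $F(s)\asymp s^{-N}$ for $s\geq1$ by \cite[Theorem 1.5]{PS}. We therefore obtain the conjectured Brownian limit.

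\begin{cor}\label{cor:grids}
Let $\cP$ be a finite union of grids with $N$ commensurability classes. If $N\geq2$, the diffusive invariance principle \eqref{eq:main1} holds. If $N=1$, then \eqref{eq:main2} holds, with a normalization of exact order $\sqrt{T\log T}$.
\end{cor}

For example, the union of $\ZZ^2$ and its rotation by an angle $\phi\in(0,\frac\pi2)$ is diffusive if $\tan\phi$ is irrational and superdiffusive otherwise. We do not evaluate the asymptotics of $\ell$ for particular configurations, and we do not know whether an admissible set can have a normalization of order strictly between $\sqrt T$ and $\sqrt{T\log T}$.

Our method originates in \cite{MT}. Given the Markov chain of impact parameters, the velocities are deterministic and the flight lengths are independent. The velocities are then controlled by twisting the transition operator with representations of $\SO(d)$. In \cite{MT} this plan relies on sharp asymptotics and a positive lower bound for the transition kernel, and neither is available for a general admissible set. We replace both by one identity (Proposition \ref{prop:poisson}): the point process seen by the particle always has the first two moments of a Poisson process. For random affine lattices this identity, and the resulting bound on large voids, are known \cite{Ath}; see also \cite{AM} for lattices and \cite{RSW} for second moment bounds for cut-and-project sets. Those proofs use a large symmetry group, whereas ours needs only the diagonal scaling built into the Boltzmann-Grad limit.

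\section{The scatterer configuration}\label{sec:conf}

We recall the hypotheses of \cite[\S1.1]{MS}, written for column vectors. A \emph{marking} is a map $\vs$ from $\cP$ to a compact metric space $\Sigma$ with a Borel probability measure $\mm$. Put
\[
\cX=\RR^d\times\Sigma,\qquad \mu=\vol\times\mm,\qquad \widetilde\cP=\{(q,\vs(q)):q\in\cP\}.
\]
Translations and linear maps act on the first factor of $\cX$. Point sets are identified with counting measures, which carry the vague topology. Fix $R:\US\to\SO(d)$, continuous away from one point, with $R(v)e_1=v$. Let $D_r=\operatorname{diag}(r^{d-1},r^{-1},\ldots,r^{-1})$ and, for $q\in\cP$,
\begin{equation}
\Xi_{q,r}(v):=D_rR(v)^{-1}\big((\widetilde\cP\setminus\{(q,\vs(q))\})-q\big).
\end{equation}

A locally finite set $\cP$ is \emph{admissible} (of density one) if the following hold for some marking, some subset $\cE\subset\cP$ of density zero, and some point processes $\Xi_\vs$ in $\cX$ whose laws depend continuously on $\vs\in\Sigma$.
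\begin{itemize}
\item[{[P1]}] $L^{-d}\#(\widetilde\cP\cap LA)\to\mu(A)$ as $L\to\infty$, for all bounded $A\subset\cX$ with $\mu(\partial A)=0$.
\item[{[P2]}] If $v$ has an absolutely continuous law, then $\Xi_{q,r}(v)$ converges in distribution to $\Xi_{\vs(q)}$ as $r\to0$. For each fixed $L$, this holds uniformly over $q\in\cP\setminus\cE$ with $\|q\|\leq Lr^{1-d}$.
\item[{[P3]}] For $(x_0,v)$ uniformly distributed in a bounded set, the probability that $D_rR(v)^{-1}(\cP-r^{1-d}x_0)$ misses $(0,s)\times\cB$ vanishes in the limit $\lim_{s\to\infty}\limsup_{r\to0}$.
\item[{[Q1]}] The law of $\Xi_\vs$ is invariant under the stabilizer $\SO(d-1)$ of $e_1$.
\item[{[Q2]}] Almost surely, no two points of $\Xi_\vs$ have the same first coordinate.
\item[{[Q3]}] For every $\epsilon>0$ there is $\varrho>0$ such that, for every $\vs$ and every ball $A\subset\RR^d$ of radius $\varrho$, the process $\Xi_\vs$ misses $A\times\Sigma$ with probability less than $\epsilon$.
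\end{itemize}

\section{The Boltzmann-Grad limit}\label{sec:BG}

Let $\Omega=\cB\times\Sigma$, with the probability measure $\pp=v_{d-1}^{-1}\vol\times\mm$. An element $\omega=(w,\vs)$ records the impact parameter of a collision and the mark of the scatterer. Given $\omega'=(w',\vs')$, consider the points of $\Xi_{\vs'}$ of the form
\begin{equation}\label{eq:first}
\big((\xi,w'-w),\vs\big),\qquad \xi>0,\quad (w,\vs)\in\Omega,
\end{equation}
and select the one with the smallest $\xi$. The law of $(\xi,(w,\vs))$ is written $k(\omega',\xi,\omega)\,d\xi\,d\pp(\omega)$, and $k$ is called the \emph{transition kernel}. Let $(\xi_n,\eta_n)_{n\geq1}$ be a Markov chain on $\RR_{>0}\times\Omega$ in which $(\xi_n,\eta_n)$ has conditional density $k(\eta_{n-1},\cdot,\cdot)$ given the past. Write $h_n\in\cB$ for the first component of $\eta_n$.

A collision with impact parameter $w\neq0$ turns the particle's frame by
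\begin{equation}
S(w)=\exp\bigg(\theta(\|w\|)\begin{pmatrix}0&-{}^t\widehat w\\ \widehat w&0\end{pmatrix}\bigg)\in\SO(d),\qquad \widehat w=\frac{w}{\|w\|}.
\end{equation}
For hard spheres the scattering angle is $\theta(u)=\pi-2\arcsin u$. The initial frame $R_0\in\SO(d)$ may be random and is counted as part of the past. Put
\begin{equation}
R_n=R_0S(h_1)\cdots S(h_n),\qquad V_n=R_ne_1,\qquad \tau_n=\sum_{j=1}^n\xi_j,\qquad Q_n=\sum_{j=1}^n\xi_jV_{j-1}.
\end{equation}
The random flight is $X_t=Q_n+(t-\tau_n)V_n$ for $\tau_n\leq t\leq\tau_{n+1}$.

The next statement collects \cite[Theorems 1.1 and 1.2]{MS} and the properties of the kernels listed after them. The chain is expressed there through velocities. By [Q1] this is equivalent to the description by frames, which we take from \cite[\S3]{Mar}.

\begin{thm}[\cite{MS}]\label{thm:MS}
Let $\cP$ be admissible of density one.

(i) Each $k(\omega',\cdot,\cdot)$ is a probability density, $k\leq1/\xibar$, and $\pp$ is a stationary measure for $(\eta_n)$. The function
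\begin{equation}\label{eq:kg}
k^{\mathrm g}(\xi,\omega):=\frac1{\xibar}\int_\xi^\infty\int_\Omega k(\omega',x,\omega)\,d\pp(\omega')\,dx
\end{equation}
is a probability density on $\RR_{>0}\times\Omega$.

(ii) For hard spheres and $r\to0$, the first collision time converges in distribution to $\xi_1$, and the curve $t\mapsto x_t-x_0$ converges weakly to $t\mapsto X_t$ on every bounded time interval. Here $R_0=R(v_0)$, and $(\xi_1,\eta_1)$ has density $k^{\mathrm g}$ and is independent of $v_0$.
\end{thm}

Since $\|x_t-x_0\|\leq t$, second moments converge as well. Theorems \ref{thm:main} and \ref{thm:msd} thus follow from the next result, which allows general scattering angles.

\begin{thm}\label{thm:flight}
Let $\cP$ be admissible of density one. Let $\theta:[0,1)\to\RR$ be measurable, and assume
\begin{equation}\label{eq:irr}
\vol\{u\in[0,1):\theta(u)\notin\pi\QQ\}>0 .
\end{equation}

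(i) If the law of $\eta_1$ is absolutely continuous with respect to $\pp$, then the conclusions of Theorem \ref{thm:main} hold with $X_{tT}$ in place of $x_{tT}-x_0$. The constant $\sigma$ depends only on $k$ and $\theta$.

(ii) If $(\xi_1,\eta_1)$ has density $k^{\mathrm g}$, then $\Exp\|X_t\|^2$ has the asymptotics \eqref{eq:msd}.
\end{thm}

\section{Outline of the proof of Theorem \ref{thm:flight}}\label{sec:outline}

Until the end of Section \ref{sec:proof} we work in the \emph{stationary setting}: the chain starts from $\eta_0$ with law $\pp$, and $R_0=I_d$. By \eqref{eq:kg},
\begin{equation}\label{eq:F}
\Exp\xi_1=\xibar,\qquad F(s)=\xibar^{\,-1}\Exp(\xi_1-s)_+ .
\end{equation}
The sequence $\underline\eta=(\eta_n)_{n\geq0}$ is a Markov chain with kernel
\[
K(\omega',\omega)=\int_0^\infty k(\omega',\xi,\omega)\,d\xi .
\]
As in \cite{MT}, once $\underline\eta$ is given, the $V_j$ are fixed and the $\xi_j$ are independent, with densities
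\begin{equation}\label{eq:cond}
\xi\mapsto\frac{k(\eta_{j-1},\xi,\eta_j)}{K(\eta_{j-1},\eta_j)}.
\end{equation}
In \cite{MT} the flights are centered at their means given all of $\underline\eta$, and the asymptotics of $k$ show that these means are negligible. We center given the past instead, and use the martingale form of Lindeberg's theorem.

Let $\cF_j$ be generated by $\eta_0$ and $(\xi_i,\eta_i)_{i\leq j}$. We look for numbers $a_n>0$ and square-integrable, $\cF_j$-measurable vectors $\Delta_{n,j}$ with $\Exp(\Delta_{n,j}\mid\cF_{j-1})=0$ such that, for all $b,\epsilon>0$ and $n\to\infty$,
\begin{gather}
\frac1{a_n}\max_{m\leq bn}\bigg(\Big\|Q_m-\sum_{j\leq m}\Delta_{n,j}\Big\|+\xi_m\bigg)\toprob0,\label{eq:M1}\\
\frac1{a_n^2}\sum_{j\leq bn}\Exp\big(\Delta_{n,j}\otimes\Delta_{n,j}\bigm|\cF_{j-1}\big)\toprob b\,I_d,\label{eq:M2}\\
\frac1{a_n^2}\sum_{j\leq bn}\Exp\big(\|\Delta_{n,j}\|^2\ind{\|\Delta_{n,j}\|>\epsilon a_n}\bigm|\cF_{j-1}\big)\toprob0 .\label{eq:M3}
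\end{gather}
The two main lemmas supply them.

\begin{lem}\label{lem:super}
If $\ell(\infty)=\infty$, then \eqref{eq:M1}--\eqref{eq:M3} can be achieved with $a_n^2=\frac2d\,\xibar\,n\,\ell(\sqrt n)$.
\end{lem}

\begin{lem}\label{lem:normal}
If $\ell(\infty)<\infty$, then \eqref{eq:M1}--\eqref{eq:M3} can be achieved with $a_n^2=n\sigma_0^2/d$, for a constant $\sigma_0^2\geq\xibar^{\,2}/12$.
\end{lem}

By the martingale invariance principle \cite[Theorem VIII.3.33]{JS}, conditions \eqref{eq:M2} and \eqref{eq:M3} imply that $u\mapsto a_n^{-1}\sum_{j\leq nu}\Delta_{n,j}$ converges weakly to $W$. Let $u\mapsto Q(u)$ be the linear interpolation of $Q_0,Q_1,\ldots$. Then \eqref{eq:M1} gives
\begin{equation}\label{eq:discrete}
\big(a_n^{-1}Q(nu)\big)_{u\in[0,b]}\Rightarrow (W(u))_{u\in[0,b]}\qquad\text{for every }b>0 .
\end{equation}

Section \ref{sec:kernel} proves the second moment identity and deduces Theorem \ref{thm:tail}. Section \ref{sec:moments} derives the moment estimates we need, and Section \ref{sec:gaps} the spectral gaps. The main lemmas are proved in Section \ref{sec:proof}. Sections \ref{sec:general} and \ref{sec:cont} lead from \eqref{eq:discrete} to Theorem \ref{thm:flight} (i), and Section \ref{sec:msd} proves part (ii).

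\section{The transition kernel}\label{sec:kernel}

Statements of the type of the next two lemmas belong to the theory developed in \cite[Chapter 2]{MS}. We include proofs of the versions we use. For a point set $Y\subset\cX$ write $Y(f)=\sum_{y\in Y}f(y)$.

\begin{lem}\label{lem:intensity}
Let $\vs\in\supp\mm$. The law of $\Xi_\vs$ is invariant under $D_a$ for every $a>0$, and its intensity measure is at most $\mu$.
\end{lem}

\begin{proof}
Both properties pass to weak limits, the second by Fatou's lemma. By [P1], $\vs$ is a limit of marks of points in $\cP\setminus\cE$. We may therefore assume $\vs=\vs(q)$ with $q\in\cP\setminus\cE$. The invariance then follows from [P2], because $D_aD_r=D_{ar}$.

Let $f\in C_c(\cX)$ be nonnegative. To prove $\Exp\Xi_\vs(f)\leq\int f\,d\mu$ we may, by [Q1], take $f$ invariant under $\SO(d-1)$. For uniformly distributed $v$ we then have
\begin{equation}\label{eq:sph}
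\Exp\,\Xi_{q,r}(v)(f)=\sum_{q'\in\cP\setminus\{q\}}f_r\big(\|q'-q\|,\vs(q')\big),
\end{equation}
where $f_r(L,\vs')$ is the mean of $f(D_rz,\vs')$ over the sphere $\|z\|=L$. Only two polar caps of radius $O(r)$ contribute to this mean. Hence $f_r(L,\vs')=O((r/L)^{d-1})$, and $f_r(L,\vs')=0$ unless $L=O(r^{1-d})$. Moreover
\[
r^{-d(d-1)}f_r(ur^{1-d},\vs')\to\frac1{u^{d-1}\vol(\US)}\int_{\RR^{d-1}}\big(f((u,y),\vs')+f((-u,y),\vs')\big)\,dy,
\]
uniformly in $\vs'$ and for $u$ in compact subsets of $\RR_{>0}$. By [P1] and polar coordinates, the terms of \eqref{eq:sph} with $\|q'-q\|\geq\delta r^{1-d}$ sum to $\int_{|x_1|\geq\delta}f\,d\mu+o(1)$. The other terms sum to $O(\delta)$, since $\#\{q'\neq q:\|q'-q\|\leq L\}=O_q(L^d)$. So \eqref{eq:sph} tends to $\int f\,d\mu$, and [P2] and Fatou's lemma finish the proof.
\end{proof}

\begin{lem}\label{lem:palm}
There is a point process $\Xi$ in $\cX$ such that, for all measurable $f\geq0$,
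\begin{equation}\label{eq:palm}
\Exp\sum_{y=(x,\vs)\in\Xi}f\big(y,(\Xi\setminus\{y\})-x\big)=\int_\cX\Exp f\big((x,\vs),\Xi_\vs\big)\,d\mu(x,\vs).
\end{equation}
\end{lem}

\begin{proof}
Let $x_0$ have a continuous density $\varphi$ with compact support, let $v$ be independent and uniform, and put $\Xi^r=D_rR(v)^{-1}(\widetilde\cP-r^{1-d}x_0)$. Consider $f(y,Y)=f_1(y)f_2(Y)$, where $f_1\in C_c(\cX)$, $f_2$ is bounded and continuous, and both are nonnegative. In the term that belongs to $q\in\cP$, replace the variable $x_0$ by $x=D_rR(v)^{-1}(q-r^{1-d}x_0)$. The left side of \eqref{eq:palm}, formed with $\Xi^r$, becomes
\begin{equation}\label{eq:campbell}
\int_{\RR^d}r^{d(d-1)}\sum_{q\in\cP}f_1(x,\vs(q))\,\Exp\Big[\varphi\big(r^{d-1}q-x_1v+O(r^d)\big)f_2\big(\Xi_{q,r}(v)\big)\Big]\,dx .
\end{equation}
Only bounded $x$ and $\|q\|=O(r^{1-d})$ contribute. By [P1] we may therefore drop the error $O(r^d)$ and the points of $\cE$. The functions $v\mapsto\varphi(z-x_1v)$, with $z$ and $x_1$ bounded, form a precompact family in $C(\US)$. So by [P2] the expectation in \eqref{eq:campbell} equals
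\[
\Exp\varphi(r^{d-1}q-x_1v)\cdot\Exp f_2(\Xi_{\vs(q)})+o(1),
\]
uniformly in $q$ and $x$. By [P1], \eqref{eq:campbell} converges to the right side of \eqref{eq:palm}.

The choice $f_2=1$ shows that the processes $\Xi^r$ are tight as $r\to0$. Let $\Xi$ be a limit along a subsequence. Take $g\in C_c(\cX)$ with $g\geq0$ and $g(x-x',\vs)=1$ whenever $(x,\vs),(x',\vs')\in\supp f_1$. Take also a continuous nonincreasing $\chi:[0,\infty)\to[0,1]$ with compact support and $\chi(0)=1$. If $f_2(Y)$ is replaced by $f_2(Y)\chi(Y(g)/M)$, the sum in \eqref{eq:palm} becomes a bounded continuous function of the configuration. Hence \eqref{eq:palm} holds for this modified function. Letting $M\to\infty$ gives \eqref{eq:palm} for $f_1f_2$, and the general case follows by a monotone class argument.
\end{proof}

The following identity is the main new ingredient.

\begin{prop}\label{prop:poisson}
For bounded measurable $f,g:\cX\to\RR$ with bounded support,
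\begin{equation}\label{eq:poisson}
\Exp\Xi(f)=\int f\,d\mu,\qquad \Exp\,\Xi(f)\Xi(g)=\int fg\,d\mu+\int f\,d\mu\int g\,d\mu .
\end{equation}
\end{prop}

\begin{proof}
The first formula is a special case of \eqref{eq:palm}. By Lemma \ref{lem:intensity}, for $\vs\in\supp\mm$ the intensity of $\Xi_\vs$ is $\mu-\delta_\vs$, where $0\leq\delta_\vs\leq\mu$ and $\delta_\vs$ is invariant under all $D_a$. By \eqref{eq:palm}, the left side of the second formula equals its right side minus
\[
\int f(x,\vs)\int g(x+z,\vs')\,d\delta_\vs(z,\vs')\,d\mu(x,\vs).
\]
It thus suffices to show that the measure $\delta(A):=\int\delta_\vs(A\times\Sigma)\,d\mm(\vs)$ on $\RR^d$ vanishes.

Let $A$ be a ball, and let $f=g$ be the indicator of $A\times\Sigma$. Then
\[
0\leq\Var\Xi(f)=\vol(A)-\int_{\RR^d}\vol\big(A\cap(A-z)\big)\,d\delta(z).
\]
Dividing by $\vol(A)$ and letting the radius grow, we obtain $\delta(\RR^d)\leq1$. Since $\delta$ is invariant under all $D_a$, the disjoint sets $\{2^j\leq|z_1|<2^{j+1}\}$, $j\in\ZZ$, have the same mass. This mass must be zero. The hyperplane $\{z_1=0\}$ is also null, because $\delta\leq\vol$.
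\end{proof}

To relate $\Xi$ to the Markov chain, we call $(t,\omega)\in\RR\times\Omega$, with $\omega=(w,\vs)$, a \emph{tube point} if $((t,-w),\vs)\in\Xi$. Let $N_s(A)$ be the number of tube points in $[0,s]\times A$. Proposition \ref{prop:poisson} gives $\Exp N_s(A)=s\,\pp(A)/\xibar$ and
\begin{equation}\label{eq:counts}
\Exp N_s(A)N_s(A')=\frac s{\xibar}\,\pp(A\cap A')+\frac{s^2}{\xibar^{\,2}}\,\pp(A)\,\pp(A') .
\end{equation}
By Lemmas \ref{lem:intensity} and \ref{lem:palm}, the tube points almost surely have distinct first coordinates. We order them accordingly. Seen from a tube point $(t,\omega')$, the later ones are exactly the points \eqref{eq:first}. Therefore \eqref{eq:palm} and the definition of $k$ yield
\begin{equation}\label{eq:pairs}
\Exp\sum f(t,\omega',t_+-t,\omega)=\frac1{\xibar}\int_\RR\Exp f(t,\eta_0,\xi_1,\eta_1)\,dt
\end{equation}
for $f\geq0$, where the sum runs over all pairs $(t,\omega'),(t_+,\omega)$ of consecutive tube points.

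\begin{proof}[Proof of Theorem \ref{thm:tail}]
At most one consecutive pair satisfies $t<0$ and $t_+>s$, and if there is one then $N_s(\Omega)=0$. By \eqref{eq:pairs} and \eqref{eq:F}, the expected number of such pairs is $F(s)$. The Cauchy-Schwarz inequality and \eqref{eq:counts} give, for $s>0$,
\begin{equation}\label{eq:void}
F(s)\leq\Prob(N_s(\Omega)=0)\leq1-\frac{(\Exp N_s(\Omega))^2}{\Exp N_s(\Omega)^2}=\frac{\xibar}{\xibar+s}.\qedhere
\end{equation}
\end{proof}

The bound on $\Prob(N_s(\Omega)=0)$ holds for every limit point of $\Xi^r$, and its proof does not use [P3]. As a by-product, [P3] is a consequence of the other hypotheses.

The moment identity also rules out deterministic relations between consecutive collisions.

\begin{prop}\label{prop:rigid}
Let $f,g$ be measurable maps from $\Omega$ to a Euclidean space, and assume $g(\eta_0)=f(\eta_1)$ almost surely. Then $f$ is constant $\pp$-almost everywhere.
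\end{prop}

\begin{proof}
Fix a Borel set $E$ and put $A=g^{-1}(E)$, $A'=f^{-1}(E)$. By \eqref{eq:pairs}, almost surely every consecutive pair of tube points satisfies $\omega'\in A\Leftrightarrow\omega\in A'$. It follows that $|N_s(A)-N_s(A')|\leq1$ for all $s$. On the other hand \eqref{eq:counts} gives
\[
\Exp\big(N_s(A)-N_s(A')\big)^2\geq\frac s{\xibar}\,\pp(A\triangle A').
\]
Hence $A=A'$ up to a null set. So either all tube points lie over $A$ or none does, which means that $N_s(A)N_s(\Omega\setminus A)=0$ almost surely. By \eqref{eq:counts} again, $\pp(A)(1-\pp(A))=0$. Thus $\pp(f^{-1}(E))\in\{0,1\}$ for every $E$.
\end{proof}

\section{Moment estimates}\label{sec:moments}

Theorem \ref{thm:tail} and \eqref{eq:F} give $\Exp(\xi_1-x)_+\leq\xibar^{\,2}/x$. Since $\xi\ind{\xi>x}\leq2(\xi-x/2)_+$, we deduce
\begin{equation}\label{eq:tails}
\Exp\big(\xi_1\ind{\xi_1>x}\big)\leq\frac{4\xibar^{\,2}}x,\qquad\Prob(\xi_1>x)\leq\frac{4\xibar^{\,2}}{x^2}.
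\end{equation}
Put
\[
H(x):=2\xibar\,\ell(x)=\Exp\big(\xi_1^2-(\xi_1-x)_+^2\big).
\]
By \eqref{eq:tails} and \eqref{eq:tail}, for $0<x\leq x'$,
\begin{gather}
H(x)-8\xibar^{\,2}\leq\Exp\min(\xi_1,x)^2\leq H(x),\label{eq:H1}\\
0\leq H(x')-H(x)\leq2\xibar^{\,2}\log(x'/x).\label{eq:H2}
\end{gather}
In particular $\ell$ is slowly varying, whether or not it is bounded.

\begin{lem}\label{lem:unif}
As $y\to\infty$,
\[
\varepsilon(y):=\sup_{\omega'\in\cB\times\supp\mm}\Prob(\xi_1>y\mid\eta_0=\omega')\to0 .
\]
\end{lem}

\begin{proof}
Given $\epsilon$, choose $\varrho$ as in [Q3]. The cylinder $(0,2\varrho^d)\times(w'+\cB)$ contains the image under $D_\varrho$ of an open ball of radius $\varrho$. Since the law of $\Xi_{\vs'}$ is $D_\varrho$-invariant, we get $\varepsilon(2\varrho^d)\leq\epsilon$.
\end{proof}

From now on, the norm of a function on $\Omega$ is its norm in $L^2(\Omega,\pp)$ unless stated otherwise.

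\begin{lem}\label{lem:mean}
Assume $\ell(\infty)=\infty$. For $x>0$ let $u_x$ be a measurable function with $0\leq u_x(\xi)\leq\min(\xi,x)$. Then, as $x\to\infty$,
\[
\big\|\Exp(u_x(\xi_1)\mid\eta_0=\cdot\,)\big\|^2=o(H(x)).
\]
\end{lem}

\begin{proof}
Split according to whether $\xi_1\leq y$, and use the Cauchy-Schwarz inequality:
\[
\Exp(u_x(\xi_1)\mid\eta_0)\leq y+\varepsilon(y)^{1/2}\,\Exp\big(u_x(\xi_1)^2\bigm|\eta_0\big)^{1/2}.
\]
By \eqref{eq:H1}, the norm of the left side is at most $y+(\varepsilon(y)H(x))^{1/2}$. Divide by $H(x)^{1/2}$, let $x\to\infty$, and then let $y\to\infty$.
\end{proof}

\section{Spectral gaps}\label{sec:gaps}

Let $(\rho,\cV)$ be a finite-dimensional orthogonal representation of $\SO(d)$. Following \cite{MT}, we consider on $L^2(\Omega,\pp;\cV)$ the operators
\begin{equation}
Pf(\omega')=\int_\Omega K(\omega',\omega)f(\omega)\,d\pp(\omega),\qquad Uf(w,\vs)=\rho(S(w))f(w,\vs).
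\end{equation}
The first is a contraction and the second is an isometry. We need three representations: the trivial one, the standard one on $\RR^d$, and conjugation on traceless symmetric matrices. The last two have no nonzero invariant vector.

\begin{prop}\label{prop:gap}
(i) The operator $P$ is compact, and its restriction to functions of mean zero has norm less than one.

(ii) If $\rho$ has no nonzero invariant vector and \eqref{eq:irr} holds, then $\|(PU)^2\|<1$.
\end{prop}

\begin{proof}
Write $P=P'+P''$, where $P'$ has kernel $\int_0^yk(\omega',\xi,\omega)\,d\xi\leq y/\xibar$. Then $P'$ is Hilbert-Schmidt. The Cauchy-Schwarz inequality gives the pointwise bound $\|P''f\|_\cV^2\leq\varepsilon(y)\,P(\|f\|_\cV^2)$, so $\|P''\|\leq\varepsilon(y)^{1/2}$. By Lemma \ref{lem:unif}, $P$ is compact. Next,
\[
\|f\|^2-\|Pf\|^2=\Exp\|f(\eta_1)-Pf(\eta_0)\|_\cV^2 .
\]
By Proposition \ref{prop:rigid}, the equality $\|Pf\|=\|f\|$ therefore holds only for constant $f$. A compact operator on a Hilbert space attains its norm, and (i) follows.

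For (ii) it suffices to show $\|PUP\|<1$. Otherwise, by compactness, $\|PUPf\|=\|f\|$ for some $f\neq0$. Applying the previous paragraph twice, we find that $f$ is a constant $u\in\cV$ and that $\rho(S(w))u$ is almost everywhere independent of $w$. Since $S(-w)=S(w)^{-1}$, the stabilizer of $u$ contains $S(w)^2$ for almost every $w$. By \eqref{eq:irr} and Fubini's theorem, we can fix $\|w\|$ so that this holds for almost every $\widehat w$ and $\theta(\|w\|)\notin\pi\QQ$. The stabilizer is a closed subgroup. It thus contains all rotations of the plane spanned by $e_1$ and $(0,\widehat w)$, first for almost every $\widehat w$ and then for every $\widehat w$. These rotations generate $\SO(d)$, so $u=0$, a contradiction.
\end{proof}

We turn the gaps into a maximal inequality by the martingale decomposition of Gordin and Lif\v sic \cite{GL}, which is also used in \cite{MT}.

\begin{lem}\label{lem:max}
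Let $f\in L^2(\Omega,\pp;\cV)$. Assume either that $\rho$ has no nonzero invariant vector, or that $\rho$ is trivial and $f$ has mean zero. Then, with $C$ independent of $f$ and $n\geq1$,
\begin{equation}\label{eq:max}
\Exp\max_{m\leq n}\Big\|\sum_{j=0}^{m-1}\rho(R_j)f(\eta_j)\Big\|_\cV^2\leq Cn\|f\|^2 .
\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{prop:gap}, the series $g=\sum_{i\geq0}(PU)^if$ converges and $\|g\|=O(\|f\|)$. Put $G_j=\rho(R_j)g(\eta_j)$. Then $\Exp(G_{j+1}\mid\cF_j)=\rho(R_j)(PUg)(\eta_j)$, and so
\[
\sum_{j=0}^{m-1}\rho(R_j)f(\eta_j)=G_0-G_m+\sum_{j=1}^m\big(G_j-\Exp(G_j\mid\cF_{j-1})\big).
\]
We have $\Exp\|G_j\|_\cV^2=\|g\|^2$ for all $j$. Apply Doob's inequality to the last sum, and use $\max_{m\leq n}\|G_m\|_\cV^2\leq\sum_{m\leq n}\|G_m\|_\cV^2$ for the boundary terms.
\end{proof}

Let $\Gamma$ be a square-integrable function on $\Omega$ with values in the symmetric $d\times d$ matrices. Applying Lemma \ref{lem:max} to its traceless part and to its centered trace, we obtain
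\begin{equation}\label{eq:lln}
\Exp\bigg\|\sum_{j=0}^{n-1}R_j\Gamma(\eta_j)R_j^{-1}-\frac nd\Big(\int\tr\Gamma\,d\pp\Big)I_d\bigg\|^2=O\big(n\|\Gamma\|^2\big).
\end{equation}

\section{Proof of the main lemmas}\label{sec:proof}

\begin{proof}[Proof of Lemma \ref{lem:super}]
Write $H_n=H(\sqrt n)$, so that $H_n\to\infty$ and $a_n^2=nH_n/d$. We truncate at
\[
y_n=\sqrt n\,H_n^{1/4},\qquad \xi_j'=\min(\xi_j,y_n).
\]
Then $y_n=o(a_n)$, and $H(y_n)\sim H_n$ by \eqref{eq:H2}. Define
\[
m_n(\omega)=\Exp(\xi_1'\mid\eta_0=\omega),\qquad \gamma_n(\omega)=\Var(\xi_1'\mid\eta_0=\omega),
\]
and put
\[
\Delta_{n,j}=\big(\xi_j'-m_n(\eta_{j-1})\big)V_{j-1}.
\]
These are martingale differences with $\|\Delta_{n,j}\|\leq y_n$. Hence the sum in \eqref{eq:M3} vanishes for large $n$.

By \eqref{eq:tails}, the probability that $\xi_j>y_n$ for some $j\leq bn$ is $O(H_n^{-1/2})$. Outside this event, $\max_{m\leq bn}\xi_m=o(a_n)$ and
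\[
Q_m-\sum_{j\leq m}\Delta_{n,j}=\sum_{j=0}^{m-1}R_j\,m_n(\eta_j)e_1\qquad(m\leq bn).
\]
By Lemmas \ref{lem:max} and \ref{lem:mean}, the maximum over $m\leq bn$ of the norm of the right side has second moment $O(n\|m_n\|^2)=o(a_n^2)$. This proves \eqref{eq:M1}.

The conditional covariance of $\Delta_{n,j}$ is $R_{j-1}\Gamma_n(\eta_{j-1})R_{j-1}^{-1}$ with $\Gamma_n=\gamma_n\,e_1\otimes e_1$. By \eqref{eq:H1} and Lemma \ref{lem:mean},
\[
\int\tr\Gamma_n\,d\pp=\Exp(\xi_1')^2-\|m_n\|^2\sim H_n .
\]
Since $\gamma_n\leq y_n^2$, we also have $\|\Gamma_n\|^2\leq y_n^2H(y_n)=O(nH_n^{3/2})$. By \eqref{eq:lln}, the sum in \eqref{eq:M2} therefore differs from $(b+o(1))a_n^2I_d$ by $O(nH_n^{3/4})=o(a_n^2)$ in $L^2$. This proves \eqref{eq:M2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:normal}]
Now $\Exp\xi_1^2=2\xibar\,\ell(\infty)$ is finite. Let $\beta(\omega)=\Exp(\xi_1\mid\eta_0=\omega)$. Using the standard representation, define
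\begin{equation}\label{eq:g}
g=(I-PU)^{-1}(\beta e_1),\qquad G_j=R_jg(\eta_j),\qquad\Delta_j=\xi_jV_{j-1}+G_j-G_{j-1}.
\end{equation}
Then $\Exp(\Delta_j\mid\cF_{j-1})=R_{j-1}(\beta e_1+PUg-g)(\eta_{j-1})=0$, and
\begin{equation}\label{eq:cob}
Q_m-\sum_{j\leq m}\Delta_j=G_0-G_m .
\end{equation}
The vectors $R_{j-1}^{-1}\Delta_j=\xi_je_1+S(h_j)g(\eta_j)-g(\eta_{j-1})$ form a square-integrable stationary sequence. Put $\sigma_0^2=\Exp\|\Delta_1\|^2$. Since $\Delta_1$ is orthogonal to $G_0$ in $L^2$, we have $\sigma_0^2=\Exp\|\xi_1e_1+G_1\|^2-\|g\|^2$, that is,
\begin{equation}\label{eq:GK}
\sigma_0^2=\Exp\xi_1^2+2\Exp\big(\xi_1\,e_1\cdot S(h_1)g(\eta_1)\big).
\end{equation}

We first bound $\sigma_0$ from below. By \eqref{eq:cob}, $n^{-1}\Exp\|Q_n\|^2\to\sigma_0^2$. Given $\underline\eta$, the $\xi_j$ are independent and the $V_j$ are fixed unit vectors, so
\[
\Exp\|Q_n\|^2\geq n\Exp\Var(\xi_1\mid\underline\eta).
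\]
The density \eqref{eq:cond} of $\xi_1$ is at most $1/(\xibar K(\eta_0,\eta_1))$. A real random variable whose density is at most $1/a$ has variance at least $a^2/12$, the uniform law being extremal. Since $\iint K\,d\pp\,d\pp=1$, Jensen's inequality gives
\[
\sigma_0^2\geq\frac{\xibar^{\,2}}{12}\Exp K(\eta_0,\eta_1)^2=\frac{\xibar^{\,2}}{12}\iint K^3\,d\pp\,d\pp\geq\frac{\xibar^{\,2}}{12}.
\]

Take $\Delta_{n,j}=\Delta_j$. Each of the sequences $\xi_j$, $\|G_j\|$, $\|\Delta_j\|$ is identically distributed and square-integrable. Hence the maxima of the first two over $j\leq bn$ are $o(\sqrt n)$ in probability, and the left side of \eqref{eq:M3} tends to zero in expectation. This proves \eqref{eq:M1} and \eqref{eq:M3}.

The conditional covariance of $\Delta_j$ is $R_{j-1}\Gamma(\eta_{j-1})R_{j-1}^{-1}$, where $\Gamma(\omega)=\Exp(\Delta_1\otimes\Delta_1\mid\eta_0=\omega)$ is integrable and $\int\tr\Gamma\,d\pp=\sigma_0^2$. Replacing $\Gamma$ by a bounded symmetric $\Gamma'$ changes the sum in \eqref{eq:M2} by $O(n\|\Gamma-\Gamma'\|_{L^1})$ in $L^1$. Thus \eqref{eq:M2} follows from \eqref{eq:lln} applied to $\Gamma'$, by letting $\Gamma'\to\Gamma$ in $L^1$.
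\end{proof}

\section{General initial data}\label{sec:general}

Deleting the first flight changes the curve $t\mapsto X_t$ by at most $2\xi_1$, uniformly in $t$. After a shift of indices, it is therefore enough to prove Theorem \ref{thm:flight} (i) for a chain that starts from $(\eta_0,R_0)$, where $\eta_0$ has a density with respect to $\pp$ and $R_0$ may depend on $\eta_0$. By conditioning on an event of probability close to one, we may assume that the density is bounded.

The law of $(\eta_0,(\xi_j,\eta_j)_{j\geq1})$ then has a bounded density with respect to the stationary law. Square-integrability and convergence in probability are preserved by this change of measure. Adjoin $R_0$ to $\cF_0$. The transition probabilities are unchanged, so the $R_0\Delta_{n,j}$ are martingale differences. The rotation $R_0$ preserves the norms in \eqref{eq:M1} and \eqref{eq:M3}, and conjugation by $R_0$ fixes the limit in \eqref{eq:M2}. All three conditions persist, and with them \eqref{eq:discrete}.

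\section{From discrete to continuous time}\label{sec:cont}

By Proposition \ref{prop:gap} (i), the stationary sequence $(\xi_j,\eta_j)$ is mixing. The ergodic theorem gives $\tau_n/n\to\xibar$ almost surely, and this remains true for the initial data of Section \ref{sec:general}.

Let $\nu$ be the inverse function of the linear interpolation of $n\mapsto\tau_n$. Then $X_t=Q(\nu(t))$, and $\nu(t)/t\to1/\xibar$ almost surely. With $n=\lceil T\rceil$ it follows that
\[
\sup_{t\in[0,1]}\big|n^{-1}\nu(tT)-t/\xibar\,\big|\to0\qquad\text{almost surely as }T\to\infty.
\]
By \eqref{eq:discrete} and the theorem on random changes of time \cite[\S17]{Bil}, the curve $t\mapsto X_{tT}/a_n$ converges weakly to $t\mapsto W(t/\xibar)$. Equivalently,
\[
\bigg(\frac{X_{tT}}{\sqrt{a_n^2/\xibar}}\bigg)_{t\in[0,1]}\Rightarrow W .
\]
In the case of Lemma \ref{lem:super} we have $a_n^2/\xibar\sim\frac2dT\ell(\sqrt T)$. In the case of Lemma \ref{lem:normal} we have $a_n^2/\xibar\sim\sigma^2T$, where
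\begin{equation}\label{eq:sigma}
\sigma^2:=\frac{\sigma_0^2}{d\,\xibar}\geq\frac{\xibar}{12d}.
\end{equation}
This completes the proof of Theorem \ref{thm:flight} (i).

\section{The mean-square displacement}\label{sec:msd}

It remains to prove Theorem \ref{thm:flight} (ii). The function $M(t):=\Exp\|X_t\|^2$ does not depend on $R_0$. We take $R_0$ Haar distributed and independent of the stationary chain, so that the sequence $(\xi_j,\eta_j,R_{j-1})$ is stationary.

Form the suspension flow with roof function $\xi_1$. Under its invariant measure $\xibar^{\,-1}\ind{0\leq u<\xi_1}\,du\,d\Prob$, the pair $(\xi_1-u,\eta_1)$ has density $k^{\mathrm g}$. The velocity $V(t)$ of our random flight is therefore a stationary process. Let $C(t)$ be the mean of $V(0)\cdot V(t)$. Then $M(t)=2\int_0^t(t-s)C(s)\,ds$. Denoting Laplace transforms by a hat, we have
\begin{equation}\label{eq:laplace}
\widehat M(\lambda)=2\lambda^{-2}\,\widehat C(\lambda).
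\end{equation}
Put $L(x)=\ell(x)$ if $\ell(\infty)=\infty$, and $L(x)=d\sigma^2/2$ otherwise. We have to show that $M(t)\sim2tL(t)$.

\begin{lem}\label{lem:laplace}
As $\lambda\downarrow0$, $\widehat C(\lambda)\sim L(1/\lambda)$.
\end{lem}

\begin{proof}
Let $u_\lambda(\xi)=(1-e^{-\lambda\xi})/\lambda$, and note that $u_\lambda(\xi)\leq\min(\xi,1/\lambda)$. Splitting according to the flight that contains time $t$, we find
\[
\widehat C(\lambda)=\widehat F(\lambda)+\frac1{\xibar}\sum_{n\geq2}\Exp\Big(u_\lambda(\xi_1)\,e^{-\lambda(\xi_2+\cdots+\xi_{n-1})}\,u_\lambda(\xi_n)\,V_0\cdot V_{n-1}\Big),
\]
where the expectations refer to the stationary chain. Each of them factorizes after conditioning on $\underline\eta$. Let $P_\lambda$ be the operator with kernel $\int_0^\infty e^{-\lambda\xi}k(\omega',\xi,\omega)\,d\xi$, and put
\[
\alpha_\lambda(\omega)=\Exp(u_\lambda(\xi_1)\mid\eta_1=\omega),\qquad\beta_\lambda(\omega)=\Exp(u_\lambda(\xi_1)\mid\eta_0=\omega).
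\]
Since $V_0\cdot V_{n-1}=e_1\cdot S(h_1)\cdots S(h_{n-1})e_1$, the $n$th expectation equals
\[
\big\langle\alpha_\lambda e_1,\,U(P_\lambda U)^{n-2}\beta_\lambda e_1\big\rangle
\]
in the standard representation. The Cauchy-Schwarz inequality gives $\|P-P_\lambda\|^2\leq\lambda y+\varepsilon(y)$ for every $y$, so $P_\lambda\to P$ in norm. By Proposition \ref{prop:gap} (ii), for small $\lambda$ the series $\sum_i(P_\lambda U)^i$ converges, and its sum tends to $(I-PU)^{-1}$ in norm. Thus
\begin{equation}\label{eq:C}
\widehat C(\lambda)=\widehat F(\lambda)+\xibar^{\,-1}\big\langle\alpha_\lambda e_1,\,U(I-P_\lambda U)^{-1}\beta_\lambda e_1\big\rangle .
\end{equation}

Suppose $\ell(\infty)=\infty$. The bound $F(s)\leq\xibar/s$ shows that $\widehat F(\lambda)=\ell(1/\lambda)+O(1)$. Moreover $\|\alpha_\lambda\|^2\leq H(1/\lambda)$ by \eqref{eq:H1}, and $\|\beta_\lambda\|^2=o(H(1/\lambda))$ by Lemma \ref{lem:mean}. The last term of \eqref{eq:C} is therefore $o(\ell(1/\lambda))$, as required.

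Suppose $\ell(\infty)<\infty$. Then $u_\lambda(\xi_1)\to\xi_1$ in $L^2$, and $\widehat F(\lambda)\to\Exp\xi_1^2/(2\xibar)$. By \eqref{eq:g}, \eqref{eq:GK} and \eqref{eq:sigma}, the right side of \eqref{eq:C} tends to $\sigma_0^2/(2\xibar)=d\sigma^2/2$.
\end{proof}

The function $L$ is slowly varying. By \eqref{eq:laplace}, Lemma \ref{lem:laplace} and Karamata's Tauberian theorem \cite[\S XIII.5]{Fel},
\begin{equation}\label{eq:kar}
\int_0^tM(s)\,ds\sim t^2L(t).
\end{equation}
Since $X_t$ has stationary increments, $|M(t+s)^{1/2}-M(t)^{1/2}|\leq M(s)^{1/2}$. Fix $\delta>0$ and take the quadratic mean over $s\in[0,\delta t]$. This gives
\[
\bigg|M(t)^{1/2}-\Big(\frac1{\delta t}\int_t^{(1+\delta)t}M(s)\,ds\Big)^{1/2}\bigg|\leq\Big(\frac1{\delta t}\int_0^{\delta t}M(s)\,ds\Big)^{1/2}.
\]
Dividing by $(tL(t))^{1/2}$ and using \eqref{eq:kar}, we obtain
\[
\limsup_{t\to\infty}\bigg|\Big(\frac{M(t)}{tL(t)}\Big)^{1/2}-\sqrt{2+\delta}\bigg|\leq\sqrt\delta .
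\]
Letting $\delta\to0$ shows that $M(t)\sim2tL(t)$. This proves Theorem \ref{thm:flight} (ii), and hence Theorem \ref{thm:msd}.

\end{document}
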